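\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\stair}{st}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\OPT}{OPT}

\title{Nearest Neighbor Search and Sparsification\\ in Symmetric Norms without Large Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
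We study $(1+\eps)$-approximate nearest neighbor search in general symmetric norms.
Our main result is that this problem is tractable whenever the norm contains no large cube:
if a symmetric norm on $\R^d$ does not contain $\ell_\infty^k$ with distortion $2$, then for fixed $k$ and $\eps$ there is a data structure with query time $\poly(d\log n)$ and space $\poly(nd)$.
This covers every symmetric norm of finite cotype.
One of our lemmas also proves a conjecture of Andoni, B{\l}asiok, and Filtser [ITCS 2023]:
if the norm does not contain $\ell_\infty^k$ with distortion $1/\eps$, then every unit vector can be randomly sparsified to $O(k^2)$ coordinates, with error $O(\eps)$ against any fixed dual unit vector.
Finally, symmetry cannot be dropped from the first result. Under SETH, no Schatten-$p$ norm with $p\neq2$ has such data structures.
\end{abstract}

\section{Introduction}

In nearest neighbor search (NNS), an $n$-point dataset $X$ in a normed space $(\R^d,\|\cdot\|)$ is preprocessed so that, given a query $q$, one can quickly report a point of $X$ near $q$.
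The answer $y$ is \emph{$c$-approximate} if $\|q-y\|\leq c\min_{x\in X}\|q-x\|$.
We say that a norm has an \emph{approximation scheme} if, for every fixed $\eps>0$, it has a $(1+\eps)$-approximate data structure with space $\poly(nd)$ and query time $\poly(d\log n)$.
The norms $\ell_1$ and $\ell_2$ have such schemes~\cite{IM98,KOR00}.
Understanding which other norms admit efficient NNS is a long-standing goal; see the survey~\cite{AIR18}.

A natural class to consider is that of \emph{symmetric} norms, which are invariant under permuting the coordinates and changing their signs.
It includes the $\ell_p$, Orlicz, Lorentz, and top-$m$ norms.
Every symmetric norm admits $\poly(\log\log n)$-approximate NNS~\cite{ANNRW17}.
An approximation scheme for the entire class is unlikely, because of $\ell_\infty$.
There, approximation below $3$ is as hard as partial match~\cite{Ind01}, which requires space $2^{\Omega(d/t)}$ with $t$ cell probes~\cite{Pat11}.
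The same difficulty arises in any norm that contains a large, nearly isometric copy of $\ell_\infty^k$, so we exclude such copies.

\begin{definition}
Let $k\geq2$. A symmetric norm is \emph{$k$-cube-free} if the sum of any $k$ disjointly supported vectors, each of norm at least $1$, has norm greater than $2$.
\end{definition}

A symmetric norm that does not contain $\ell_\infty^k$ with distortion $2$ is $k$-cube-free.
So is one with cotype $q$ and cotype constant $C$, for $k>(2C)^q$.
Examples with $k$ independent of $d$ include $\ell_p$ for $p<\infty$, Orlicz norms whose function satisfies $G(2t)=O(G(t))$, the Lorentz norms $\ell_{p,1}$, and the sum of the largest $d/100$ absolute values.
The published algorithms for symmetric norms lose at least a constant factor even on this subclass, which leaves the following question.

\begin{question}\label{que:scheme}
Does every $k$-cube-free symmetric norm, for fixed $k$, have an approximation scheme?
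\end{question}

The same obstruction appears in communication complexity.
Following Andoni, B{\l}asiok, and Filtser~\cite{ABF23}, an \emph{$(\eps,\beta,D)$-sparsification} of a norm is a random map $\phi$ from its unit ball to vectors with at most $D$ nonzero coordinates, such that
\[
 \forall\, \|v\|\leq1,\ \|w\|_*\leq1,\qquad
 \Pr\bigl[\,|\langle\phi(v),w\rangle-\langle v,w\rangle|>\eps\,\bigr]\leq\beta ,
\]
where $\|\cdot\|_*$ is the dual norm.
They showed that a copy of $\ell_\infty^k$ with distortion $1/\eps$ forces $\Omega(k)$ bits of one-way communication for estimating $\langle v,w\rangle$.
For symmetric norms with no such copy, they obtained $D=k^{O(\log\log k)}\log^2d$, and conjectured the following.

\begin{conjecture}[\cite{ABF23}]\label{conj:abf}
Every symmetric norm that does not contain $\ell_\infty^k$ with distortion $1/\eps$ has an $(O(\eps),1/3,k^{O(1)})$-sparsification.
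\end{conjecture}

\subsection{Our Results}

Our main theorem, proved in Section~\ref{sec:nns}, answers Question~\ref{que:scheme} positively.

\begin{theorem}\label{thm:nns}
For every $k\geq2$ and $0<\eps\leq1/2$ there is $\kappa=(1/\eps)^{O(\log k)}$ with the following property.
Every $k$-cube-free symmetric norm on $\R^d$ has a $(1+\eps)$-approximate NNS data structure with space and preprocessing time $(nd)^{\kappa}$ and query time $(\kappa d\log n)^{O(1)}$.
\end{theorem}

Our construction loosely resembles the reduction of Krauthgamer and Petruschka~\cite{KP26b} from $2$-hop spanners to locality-sensitive hashing.
In that reduction, two close points share a middle vertex and both try to guess it.
A translation keeps their degrees, and hence the cost of guessing, under control.
They use this to prove a lower bound, and our algorithm can be described in similar terms.
Our middle vertices are the coordinates, and at a given scale a point is adjacent to the coordinates on which it is large.
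We translate by a data point near the query, and then guess middle vertices at a rate inversely proportional to the degree.
This estimates the number of coordinates on which two points differ at that scale.

The main difficulty is in combining the scales.
Unlike $\ell_p$, a general symmetric norm is not determined by a sum over the coordinates, so the estimates cannot simply be added.
Nor can we make all $\Theta(\log d)$ estimates reliable, since that would cost space $n^{\Theta(\log d)}$.
We use cube-freeness to find a probability measure on the scales under which every light set of scales has small norm, and we divide the guesses according to this measure.

The same measure, now placed on coordinates, proves Conjecture~\ref{conj:abf} in Section~\ref{sec:sparsify}.
This proof needs only invariance under sign changes, in which case the norm is called \emph{unconditional}.

\begin{theorem}\label{thm:sparsify}
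Let $0<\eps\leq1$. Every unconditional norm that does not contain $\ell_\infty^k$ with distortion $1/\eps$ has a $(29\eps,1/3,D)$-sparsification with $D=O(\min\{k/\eps,k^2\})$.
\end{theorem}

One might hope that Theorem~\ref{thm:nns} holds for all norms of finite cotype.
Appendix~\ref{app:schatten} refutes this, assuming the Strong Exponential Time Hypothesis (SETH), already for the nuclear norm.
We do not prove a converse to Theorem~\ref{thm:nns} when $k$ grows slowly with $d$, and we have not optimized $\kappa$.

\subsection{Related Work}

For $\ell_p$ with $p>2$ and query time $\poly(d\log n)$, the published approximation factors are $2^{O(p)}$~\cite{BG19} and $p^{O(1)+\log\log p}$~\cite{KP26a} with polynomial space, and $p^{O(1)}$ with space $n^{O(\log p)}\poly(d)$~\cite{KPS25}.
These works repeatedly recenter the dataset at the current answer and then apply a Mazur map.
We borrow the recentering, but replace the Mazur map by a sketch with small additive error.
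Data-dependent hashing achieves constant approximation with query time $n^{\alpha}$, for any fixed $\alpha>0$, in $\ell_p$ and Schatten-$p$ norms~\cite{ANNRW18a,ANNRW18b}.

Several other ingredients have known sources.
Indexing a table by a sketch of the query goes back to~\cite{KOR00}.
Estimating a norm from subsampled level sets is standard in streaming~\cite{IW05,BBCKY17}.
Lemma~\ref{lem:control} is a quantitative version of the classical control measures~\cite{BDS55}, and is close in spirit to factorization theorems for spaces of finite cotype~\cite{MP76,Pis86}.
The estimator in Section~\ref{sec:sparsify} is importance sampling, which~\cite{ABF23} used for $\ell_p$.

\section{Preliminaries}

\paragraph{Symmetric norms.}
Unconditional norms are monotone in the absolute values of the coordinates.
We scale symmetric norms so that $\|e_1\|=1$, which gives $\|x\|_\infty\leq\|x\|\leq\|x\|_1$.
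We write $x_A$ for $x$ with the coordinates outside $A$ set to zero, and $x^*$ for the nonincreasing rearrangement of $(|x_i|)_i$.
Let $\lambda_x(t)=|\{i:|x_i|>t\}|$.

\begin{fact}\label{fact:union}
In a symmetric norm, if $\lambda_x(t)\leq\lambda_y(t)+\lambda_z(t)$ for all $t>0$, then $\|x\|\leq\|y\|+\|z\|$.
\end{fact}

\begin{proof}
The $d$ largest of the $2d$ numbers $|y_i|,|z_i|$, in sorted order, dominate $x^*$ coordinatewise.
They form the sum of a rearranged restriction of $|y|$ and a rearranged restriction of $|z|$.
\end{proof}

\paragraph{Cubes.}
A norm \emph{contains $\ell_\infty^k$ with distortion $\Gamma$} if some linear map $T$ satisfies $\|c\|_\infty/\Gamma\leq\|Tc\|\leq\|c\|_\infty$ for all $c\in\R^k$.
In an unconditional norm, suppose that $u_1,\ldots,u_k$ are disjointly supported, with $\|u_j\|\geq\alpha>0$ and $\|\sum_ju_j\|\leq\Gamma\alpha$.
Then $Tc=\sum_jc_ju_j/(\Gamma\alpha)$ is such a map.

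The next fact is the blocking argument of James~\cite{Jam64}.
It follows by induction on $b$, grouping the vectors $k$ at a time.

\begin{fact}\label{fact:james}
In a $k$-cube-free norm, for every integer $b\geq1$, the sum of $k^b$ disjointly supported vectors of norm at least $\alpha>0$ has norm greater than $2^b\alpha$.
\end{fact}

\paragraph{Model.}
We work on a real RAM with an oracle that evaluates the norm, and assume $n\geq2$.
A data structure must answer each fixed query correctly with probability at least $2/3$.

\section{Nearest Neighbor Search}\label{sec:nns}

The core of Theorem~\ref{thm:nns} is the following sketch.
Only $q$ is compressed, and the decoder knows $y$ in full.
The length is proportional to $\log d+\log(1/\beta)$ rather than to the product of these terms, which is what makes the space polynomial.

\begin{lemma}\label{lem:sketch}
Fix a $k$-cube-free symmetric norm on $\R^d$ and $0<\eps,\beta\leq1/2$.
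There are a map $\sigma$ from the unit ball to $\{0,1\}^L$, where $L=(1/\eps)^{O(\log k)}\log(d/\beta)$, and a decoder $\Dec$, which share their randomness, such that
\[
 \forall\,\|q\|,\|y\|\leq1,\qquad
 \Pr\Bigl[\,\bigl|\Dec(\sigma(q),y)-\|q-y\|\bigr|>\eps\,\Bigr]\leq\beta .
\]
The randomness can be stored, and both maps evaluated, in space and time $\poly(d,L)$.
\end{lemma}

We begin by deriving the theorem from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:nns}]
Let $\eps'=\eps/32$. For every $z\in X$, store in sorted order the radii
\[
 \mathcal R_z=\bigl\{2^{h-1}\|y-z\| \;:\; y\in X\setminus\{z\},\ \ h=0,\ldots,\lceil\log_2(1/\eps')\rceil\bigr\}.
\]
There are $N=O(n^3\log(1/\eps))$ triples $(z,r,y)$ with $z,y\in X$ and $r\in\mathcal R_z$.
Draw one sketch from Lemma~\ref{lem:sketch} with accuracy $\eps'$ and $\beta=1/(10N)$.
For every $z\in X$ and $r\in\mathcal R_z$, build a table indexed by $\{0,1\}^L$.
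Its entry at a string $\omega$ is a point $y\in X$ that minimizes $\Dec(\omega,\frac{y-z}{2r})$ subject to $\|y-z\|\leq2r$.
Finally, draw a standard Gaussian vector $\xi\in\R^d$ and sort $X$ by $\langle\xi,x\rangle$.

Given a query $q$, use binary search to find the point $z\in X$ minimizing $|\langle\xi,q-z\rangle|$.
Then perform $T=\lceil\log_2(125nd)\rceil+1$ rounds, and report the final $z$.
In each round, compute $\rho=\|q-z\|$ and search for a radius $r\in\mathcal R_z\cap[\rho,2\rho)$.
If there is one, replace $z$ by the entry at $\sigma(\frac{q-z}{2r})$ in the table of $(z,r)$. Otherwise keep $z$.
The space and time bounds follow from $L=(1/\eps)^{O(\log k)}\log(nd)$.

For correctness, let $x$ be a nearest neighbor of $q$, and let $\OPT=\|q-x\|$.
With probability at least $1-2/25$, we have $|\langle\xi,q-x\rangle|\leq5\|q-x\|_2$ and also $|\langle\xi,q-y\rangle|\geq\|q-y\|_2/(25n)$ for all $y\in X$.
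The norm is within a factor $\sqrt d$ of $\ell_2$ in either direction, so the initial distance is $\rho_0\leq125nd\cdot\OPT$.
By a union bound, with probability at least $9/10$ the decoder is accurate on $\frac{q-z}{2r}$ and $\frac{y-z}{2r}$ for all triples $(z,r,y)$ in which both vectors lie in the unit ball.
Assume that both events occur.

We claim that a round that starts at distance $\rho$ ends at distance at most $\OPT+\eps\rho/4$.
This is clear if $z=x$, since then either $z$ is kept or the first case below applies.
In general, $\|x-z\|\leq2\rho$.
If a radius $r$ is found, then $x$ is a candidate in the table of $(z,r)$.
The stored point is therefore at distance at most $\OPT+2\eps'\cdot2r\leq\OPT+8\eps'\rho$ from $q$.
If no radius is found and $z\neq x$, consider the doubling sequence of radii that starts at $\|x-z\|/2\leq\rho$.
It misses $[\rho,2\rho)$, so all its terms are below $\rho$.
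Hence $\|x-z\|<2\eps'\rho$, and $\rho\leq\OPT+2\eps'\rho$.
This proves the claim, and the final distance is at most
\[
 \frac{\OPT}{1-\eps/4}+(\eps/4)^T\rho_0\leq(1+\eps)\OPT. \qedhere
\]
\end{proof}

\begin{remark}
The space can be made nearly linear at the cost of a slower query.
For $0<\alpha\leq1$, split $X$ into groups of $n^{\alpha/\kappa}$ points, query each group, and report the best answer.
For fixed $k$ and $\eps$, this takes space $O(n^{1+\alpha}d^\kappa)$ and query time $n^{1-\alpha/\kappa}\poly(d\log n)$.
\end{remark}

Here is the idea behind Lemma~\ref{lem:sketch}.
The norm of $q-y$ is determined by the counts $\lambda_{q-y}(t)$, and a geometric sequence of thresholds $t$ suffices.
At one threshold, a constant number of bits estimates the count with constant probability, up to a small fraction of the degrees of $q$ and $y$.
Errors of this size are harmless, because in a cube-free norm a small fraction of every level of a vector has small norm.
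However, the estimate fails completely at some thresholds, and then the error can be as large as the degree of $q$.
We therefore repeat each estimate a number of times proportional to a weight that depends only on $q$.
With high probability the failed thresholds have small total weight, and the weights are chosen so that this implies small norm.

\subsection{Guessing the Middle Vertices at One Scale}

For $u,v\in\Z^d$ and an integer $M\geq1$, let $D(u,v)=|\{i:|u_i-v_i|>M\}|$.
View each vector as adjacent to the coordinates in its support.

\begin{lemma}\label{lem:one-scale}
Let $s\geq1$ be an integer and $0<\eta<1$.
There is a random encoding of vectors $u\in\Z^d$ by $B=\poly(M/\eta)$ bits with the following property.
If $|\supp u|\leq s$, then for every $v\in\Z^d$, a decoder that knows $v$, the encoding, and the randomness outputs an integer that, with probability at least $3/4$, is within $\eta(s+|\supp v|)$ of $D(u,v)$.
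\end{lemma}

\begin{proof}
Let $\Lambda=\max\{1,\lfloor\eta^3s/32\rfloor\}$, $H=2048/\eta^4$, and $P=\lceil16(H^2+(2M+1)H)\rceil$.
The randomness consists of a set $S\subseteq[d]$ that contains each coordinate independently with probability $1/\Lambda$, and uniformly random functions $g:[d]\to[P]$ and $h:\Z\to[P]$.
The encoding lists the pairs $(g(i),h(u_i))$ for $i\in S\cap\supp u$.
If there are more than $H$ such pairs, it is an arbitrary string.

If $|\supp v|\geq s/\eta$, the decoder outputs $D(0,v)$, whose error is at most $s\leq\eta|\supp v|$.
Otherwise $U=\supp u\cup\supp v$ has size at most $2s/\eta$, and the decoder tries to compute
\[
 Z=\Lambda\cdot|\{i\in S\cap U:|u_i-v_i|>M\}|.
\]
The mean of $Z$ is $D(u,v)$.
Its variance is zero if $\Lambda=1$, and at most $\Lambda|U|\leq\eta^2s^2/16$ otherwise.
By Chebyshev's inequality, $|Z-D(u,v)|\leq\eta s$ with probability at least $15/16$.
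Moreover, $1/\Lambda\leq64/(\eta^3s)$, so $\mathbb E|S\cap U|\leq128/\eta^4$.
Thus $|S\cap U|\leq H$ with probability at least $15/16$.

Fix such an $S$.
With probability at least $15/16$, the function $g$ is injective on $S\cap U$, and every $i\in S\cap U$ with $|u_i-v_i|>M$ satisfies $h(u_i)\notin\{h(v_i+b):|b|\leq M\}$.
The decoder uses $g$ to match the listed pairs with the coordinates of $S\cap\supp v$.
An unmatched pair has $v_i=0$, and an unmatched coordinate has $u_i=0$.
The decoder thus knows $h(u_i)$ and $v_i$ for every $i\in S\cap U$, and it recovers $Z$ exactly.
The total failure probability is at most $3/16$.
\end{proof}

We apply this lemma only to vectors with entries of magnitude $\poly(dM)$, so $h$ can be stored explicitly.

\subsection{A Control Measure}

\begin{lemma}\label{lem:control}
Fix an unconditional norm, a vector $v\in\R^d$, $\delta>0$, and an integer $K\geq1$.
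Suppose that there are no $K$ pairwise disjoint sets $A\subseteq[d]$ with $\|v_A\|\geq\delta$.
Then there is a probability distribution $\pi$ on $[d]$ such that
\[
 \|v_A\|\geq2\delta\quad\Longrightarrow\quad\pi(A)\geq\frac1{8K}.
\]
\end{lemma}

\begin{proof}
Suppose not.
By the minimax theorem, there is a distribution on sets $A$ with $\|v_A\|\geq2\delta$ under which every coordinate is covered with probability less than $1/(8K)$.
Draw $2K$ independent sets $A_1,\ldots,A_{2K}$ from it, and let $A_j'=A_j\setminus\bigcup_{l\neq j}A_l$.

Condition on $A_j$, choose $w$ with $\|w\|_*=1$ and $\langle v_{A_j},w\rangle=\|v_{A_j}\|$, and define the measure $\mu(A)=\sum_{i\in A}|v_iw_i|$.
Then $\mu(A_j)\geq2\delta$, and unconditionality gives $\mu(A)\leq\|v_A\|$ for every $A$.
Each coordinate of $A_j$ lies in one of the other sets with probability less than $1/4$.
By Markov's inequality, with probability at least $1/2$ we have $\|v_{A_j'}\|\geq\mu(A_j')\geq\mu(A_j)/2\geq\delta$.
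Hence, in some outcome, at least $K$ of the disjoint sets $A_j'$ satisfy $\|v_{A_j'}\|\geq\delta$, a contradiction.
\end{proof}

\subsection{Combining the Scales}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Let $M=\lceil16/\eps\rceil$, and let $\delta$ be the largest power of $1/2$ that is at most $\eps/(52M)$. Set
\[
 K=k^{\log_2(1/\delta)},\qquad \eta=\frac1{3K},\qquad W=\lceil2M\ln(1/\delta)\rceil,\qquad m=64K\ln(2d/\beta).
\]
Note that $K=(1/\eps)^{O(\log k)}$ and $(1+1/M)^{-W}\leq\delta$.
The thresholds are $t_j=2(1+1/M)^{-j}$ for $j=0,\ldots,J$, where $J=O(M\log(Md))$ is the first index with $t_J\leq1/(Md)$.

For a sequence $E=(E_0,\ldots,E_J)$ of nonnegative integers, define its \emph{staircase} $\stair(E)\in\R^d$ by
\[
 \stair(E)_i=\max\{t_j:E_j\geq i\},
\]
where $\max\emptyset=0$, and let $\Phi(E)=\|\stair(E)\|$.
Since $\lambda_{\stair(E)}(t)=\min\{d,\max_{j:t_j>t}E_j\}$, Fact~\ref{fact:union} gives
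\begin{equation}\label{eq:subadd}
 E\leq F+G\quad\Longrightarrow\quad\Phi(E)\leq\Phi(F)+\Phi(G).
\end{equation}

\paragraph{From the norm to counts.}
Let $u^j,v^j\in\Z^d$ be the vectors $Mq/t_j$ and $My/t_j$, rounded coordinatewise toward zero.
Let $D_j=D(u^j,v^j)$, and write $D$ for the sequence $(D_j)_j$.
We claim that
\begin{equation}\label{eq:discretize}
 \bigl|\Phi(D)-\|q-y\|\bigr|\leq8/M.
\end{equation}
Put $x=q-y$, so that $x_i^*\leq\|x\|\leq2$.
Rounding changes $Mx_i/t_j$ by less than $2$.
Thus $D_j$ counts every coordinate with $|x_i|\geq(1+2/M)t_j$, and it counts only coordinates with $|x_i|>(1-1/M)t_j$.
The second property gives $\stair(D)_i\leq(1+2/M)x_i^*$.

For the other direction, take the smallest $j$ with $(1+2/M)t_j\leq x_i^*$.
If it exists, then $j\geq1$ and $D_j\geq i$, so $\stair(D)_i\geq t_j\geq(1-3/M)x_i^*$.
If it does not, then $x_i^*<2/(Md)$.
Altogether $|\stair(D)_i-x_i^*|\leq3x_i^*/M+2/(Md)$ for every $i$, which implies~\eqref{eq:discretize}.

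\paragraph{Classes and weights.}
The degrees of $q$ and $y$ at threshold $j$ are
\[
 n_j=|\supp u^j|=|\{i:|q_i|\geq t_j/M\}|\qquad\text{and}\qquad n'_j=|\supp v^j|.
\]
If $n_j\geq1$, we say that $j$ has \emph{class} $a=\lfloor\log_2n_j\rfloor$.
The sequence $n_j$ is nondecreasing, so each class is an interval of indices.
Let $\theta_a$ be the largest threshold in class $a$.
Call the first $W$ indices of each class \emph{active}, or all of them if the class has fewer.
An inactive index $j$ of class $a$ satisfies $t_j\leq\delta\theta_a$.

For $0\leq a\leq\lfloor\log_2d\rfloor$, define the disjoint blocks $I_0=\{1\}$ and $I_a=\{2^{a-1}+1,\ldots,2^a\}$.
For a set $\cC$ of classes, let $I_\cC=\bigcup_{a\in\cC}I_a$.
For every nonempty class $a$,
\begin{equation}\label{eq:block}
 2^{a+1}\leq4|I_a|\qquad\text{and}\qquad Mq_i^*\geq\theta_a\quad\text{for all }i\in I_a.
\end{equation}
Since $\|q^*\|\leq1$, Fact~\ref{fact:james} shows that Lemma~\ref{lem:control} applies to $q^*$ with parameters $\delta$ and $K$.
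Summing the resulting measure over each block gives weights $\pi_a\geq0$ with $\sum_a\pi_a\leq1$ and
\begin{equation}\label{eq:weights}
 \|q^*_{I_\cC}\|\geq2\delta\quad\Longrightarrow\quad\sum_{a\in\cC}\pi_a\geq\frac1{8K}.
\end{equation}
There are at most $2d$ sets $\cC$, so the encoder can find such weights by linear programming.

\paragraph{The sketch.}
Let $\ell_a=\lceil m\pi_a+8\ln W\rceil$.
For every active index $j$ of class $a$, encode $u^j$ independently $\ell_a$ times using Lemma~\ref{lem:one-scale}, with $s=2^{a+1}$.
The shared randomness contains an independent seed for every possible triple of index, class, and repetition number.

The sketch $\sigma(q)$ consists of these encodings, the numbers $\ell_a$ in unary, and the classes of all indices (including which have $n_j=0$).
The classes form a nondecreasing sequence, so $O(J+\log d)$ bits describe them.
The total length is
\[
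 O\bigl(J+WB(m+\log(2d)\log W)\bigr)=(1/\eps)^{O(\log k)}\log(d/\beta).
\]

The decoder computes estimates $\widehat D_j$ and outputs $\Phi(\widehat D)$.
If $n_j=0$ or $j$ is inactive, it sets $\widehat D_j=D(0,v^j)$.
If $j$ is active and of class $a$, it takes a median of the $\ell_a$ estimates.
It then moves this median to the closest nonnegative integer within $2^{a+1}$ of $D(0,v^j)$.
The true value $D_j$ is one of these integers, so the move does not increase the error.
Let $E_j=|\widehat D_j-D_j|$.
Then $E_j=0$ if $n_j=0$, and by~\eqref{eq:block} every index of class $a$ satisfies
\begin{equation}\label{eq:worst}
 E_j\leq2^{a+2}\leq8|I_a|.
\end{equation}

\paragraph{The bad classes have small norm.}
Call a class $a$ \emph{bad} if one of its active indices has $E_j>\eta(2^{a+1}+n_j')$.
By Hoeffding's inequality, this happens with probability at most $We^{-\ell_a/8}\leq e^{-m\pi_a/8}$, independently for different classes.
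Hence a fixed set of classes of total weight at least $1/(8K)$ is entirely bad with probability at most $e^{-m/(64K)}=\beta/(2d)$.
Take a union bound over all such sets and apply~\eqref{eq:weights}.
With probability at least $1-\beta$, the set $\cC$ of bad classes satisfies $\|q^*_{I_\cC}\|<2\delta$.
Assume this from now on.

\paragraph{Summing the errors.}
An active index in a class that is not bad has $E_j\leq\eta(2n_j+n_j')\leq\max\{n_j,n_j'\}/K$, and $E_j$ is an integer.
For an index $j$ of class $a$, let $F_j=|I_a|$ if $a$ is bad, and let $G_j=|I_a|$ if $j$ is inactive.
All other entries of $F$ and $G$ are zero.
Together with~\eqref{eq:worst}, we obtain for every $j$
\[
 E_j\leq\lfloor n_j/K\rfloor+\lfloor n_j'/K\rfloor+8F_j+8G_j.
\]
We bound $\Phi$ on each term.

The staircase of $(\lfloor n_j/K\rfloor)_j$ is dominated by $Mw$, where $w=(q^*_K,q^*_{2K},\ldots)$ is padded with zeros.
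The restrictions of $q^*$ to the $K$ residue classes modulo $K$ are disjointly supported, and each has norm at least $\|w\|$.
Fact~\ref{fact:james} therefore gives $\|w\|\leq\delta$, so this term contributes at most $M\delta$.
The same argument with $y$ in place of $q$ handles the second term.

If $j$ lies in a bad class $a$, then by~\eqref{eq:block} the vector $Mq^*_{I_\cC}$ has at least $F_j$ entries of size at least $t_j$.
It therefore dominates $\stair(F)$ after rearrangement, and $\Phi(F)\leq2M\delta$.
Similarly, if $j$ is inactive, then $\delta Mq^*$ has at least $G_j$ entries of size at least $\delta\theta_a\geq t_j$.
Hence $\Phi(G)\leq M\delta$.

By~\eqref{eq:subadd},
\[
 |\Phi(\widehat D)-\Phi(D)|\leq\Phi(E)\leq(1+1+16+8)M\delta\leq\eps/2.
\]
Since $8/M\leq\eps/2$, the lemma follows from~\eqref{eq:discretize}.
\end{proof}

\section{From Control Measures to Sparsification}\label{sec:sparsify}

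To prove Theorem~\ref{thm:sparsify}, we view $\langle v,w\rangle$ as a sum over the $2$-hop paths $v\to i\to w$, and guess the middle vertex $i$ according to the control measure of $v$.
This measure does not depend on $w$, so it may give too little probability to coordinates that matter for $w$.
Such coordinates form a set of small measure, however, and hence contribute little.

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
If $d<k$, take $\phi(v)=v$.
Otherwise, $k$ normalized basis vectors span a copy of $\ell_\infty^k$ with distortion $k$, so $k>1/\eps$.
It thus suffices to achieve $D=O(k/\eps)$.

Fix $v$ with $\|v\|\leq1$.
Any $k$ disjoint sets $A$ with $\|v_A\|\geq\eps$ would yield a copy of $\ell_\infty^k$ with distortion $1/\eps$.
Hence Lemma~\ref{lem:control} applies with $K=k$ and $\delta=\eps$. Let $\pi$ be the resulting distribution.
Let $H=\{i:\pi_i\geq1/(16k)\}$, so that $|H|\leq16k$.
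A set $A$ disjoint from $H$ can be split greedily into at most $1+16k\pi(A)$ parts, each of measure less than $1/(8k)$.
By the triangle inequality,
\begin{equation}\label{eq:linear}
 \|v_A\|\leq2\eps+32k\eps\,\pi(A).
\end{equation}
Draw $m=\lceil384k/\eps\rceil$ independent coordinates $i_1,\ldots,i_m$ from $\pi$, and define
\[
 \phi(v)=v_H+\frac1m\sum_{l:\,i_l\notin H}\frac{v_{i_l}}{\pi_{i_l}}\,e_{i_l}.
\]
This vector has at most $16k+m=O(k/\eps)$ nonzero coordinates.

Now fix $w$ with $\|w\|_*\leq1$, and let $\mu_i=|v_iw_i|$.
By unconditionality, $\mu(A)\leq\|v_A\|\leq1$ for every $A$.
Let $A=\{i\notin H:\mu_i>64k\eps\,\pi_i\}$.
By~\eqref{eq:linear} we have $\mu(A)\leq2\eps+\mu(A)/2$, and so $\mu(A)\leq4\eps$.

The coordinates in $H$ cause no error.
The coordinates in $A$ contribute at most $4\eps$ in absolute value to $\langle v,w\rangle$.
Their contribution to $\langle\phi(v),w\rangle$ has expected absolute value at most $4\eps$, so it exceeds $24\eps$ with probability at most $1/6$.
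On the remaining coordinates the estimator is unbiased, because there $\pi_i=0$ implies $\mu_i=0$.
Its variance is at most
\[
 \frac1m\sum_{i\notin H\cup A,\ \pi_i>0}\frac{\mu_i^2}{\pi_i}\leq\frac{64k\eps}{m}\leq\frac{\eps^2}{6}.
\]
By Chebyshev's inequality, its error exceeds $\eps$ with probability at most $1/6$.
With probability at least $2/3$, the total error is therefore at most $29\eps$.
\end{proof}

\appendix

\section{No Approximation Scheme for Schatten Norms}\label{app:schatten}

The Schatten-$p$ norm of a matrix is the $\ell_p$ norm of its singular values.
For $p<\infty$ it has cotype $\max\{2,p\}$, with a constant independent of the dimension~\cite{TJ74}, so it contains no large cubes.
Nevertheless, the analogue of Theorem~\ref{thm:nns} fails for every $p\neq2$.

\begin{theorem}\label{thm:schatten}
Fix $1\leq p<\infty$ with $p\neq2$, and fix $1\leq c<2^{|1/2-1/p|}$ and $0<\gamma<1$.
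Assuming randomized SETH, no $c$-approximate NNS data structure for $d\times d$ matrices under the Schatten-$p$ norm has preprocessing time $\poly(nd)$ and query time $n^{1-\gamma}\poly(d)$.
\end{theorem}

We follow the framework of Rubinstein~\cite{Rub18}, and add a gadget whose gap does not deteriorate as the messages get longer.
The gadget uses anticommuting matrices, which were used in~\cite{RV20} to bound dimension reduction in the nuclear norm.

We need two known results.
First, SETH implies that there is no $\gamma'>0$ such that, for every constant $C$, Orthogonal Vectors on two sets of $n$ vectors in $\{0,1\}^{C\log n}$ can be solved in time $O(n^{2-\gamma'})$~\cite{Wil05}.
Second, for every $2\leq T\leq m$ there is a computationally efficient Merlin--Arthur protocol for disjointness of two subsets of $[m]$~\cite{Rub18}.
In it, Merlin sends Alice $O(m\log T/T)$ bits, Alice and Bob toss $O(\log m)$ shared coins, and Bob sends Alice $O(T\log T)$ bits.
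If the sets are disjoint, some message of Merlin makes Alice always accept.
Otherwise, she accepts with probability at most $1/2$ for every message.

\begin{proof}
Let $X_b$ and $Z_b$ be the real Pauli matrices acting on the $b$-th factor of $(\R^2)^{\otimes N}$.
For $S\subseteq[N]$, let $Z_S=\prod_{b\in S}Z_b$.
If $b\in S$, then $Z_S$ and $X_b$ anticommute, and $(Z_S-X_b)^2=2I$.
If $b\notin S$, they commute, and $(Z_S-X_b)^2=2(I-Z_SX_b)$, where $Z_SX_b$ is a traceless symmetric involution.
Therefore,
\[
 2^{-N}\|Z_S-X_b\|_{S_p}^p=
 \begin{cases}2^{p/2}&\text{if }b\in S,\\ 2^{p-1}&\text{if }b\notin S.\end{cases}
\]
Denote the smaller value by $\alpha$, so that the larger one is $2^{|p/2-1|}\alpha$.
Choose $\theta>0$ with $\theta+(1-\theta)2^{|p/2-1|}>c^p$.
Repeat the verification in the protocol a constant number of times, so that its soundness error is at most $\theta$.
Let $[N]$ be the set of Bob's possible messages, and let $m=C\log n$.

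Fix a message of Merlin.
Map each of Bob's vectors to a block-diagonal matrix with one block for each outcome of the coins.
The block is $X_b$, where $b$ is the message he sends on that outcome.
Map each of Alice's vectors similarly, using the block $Z_S$.
Here $S$ is the set of messages she accepts if $p>2$, and its complement if $p<2$.
For constant $C$ and $T$, these matrices have dimension $d=\poly(\log n)$.

For a non-orthogonal pair, $\|\cdot\|_{S_p}^p/d$ exceeds $c^p\alpha$ under every message of Merlin.
For an orthogonal pair, it equals $\alpha$ under some message.
It thus suffices to enumerate Merlin's messages, find a $c$-approximate nearest neighbor of each of Alice's matrices among Bob's, and test the reported pairs for orthogonality.

Suppose the preprocessing time is $n^a\poly(d)$ with $a\geq1$.
Split Bob's matrices into groups of size $n^{1/(2a)}$, and query every group with each of Alice's matrices.
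For one message of Merlin, this takes time $n^{2-\gamma/(2a)}\poly(\log n)$.
There are $n^{O(C\log T/T)}$ messages, which is at most $n^{\gamma/(4a)}$ for a large enough constant $T$.
The total time is $O(n^{2-\gamma/(5a)})$ for every $C$, contradicting SETH.
\end{proof}

\end{document}
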